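# The exact depth of parallel log-concave sampling

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how many rounds of parallel gradient queries are needed to sample from a smooth, strongly log-concave distribution on $\mathbb R^d$ with condition number $\kappa$. With polynomially many queries per round and $2\le\kappa\le d^{o(1)}$, the answer is $(1+o(1))\,c_\kappa\log d$, where

$$c_\kappa=\frac{1}{-2\log(1-\kappa^{-1/2})}\sim\frac{\sqrt\kappa}{2}.$$

This holds for every total variation error between $0.99$ and $\exp(-d^{o(1)})$. For fixed $\kappa$ and $\lceil c\log d\rceil$ rounds with $c<c_\kappa$, the optimal number of queries per round is $\exp(\widetilde\Theta(d^{1-c/c_\kappa}))$. These results answer two questions of Dogariu. Previously, the coefficient of $\log d$ was only known to lie between a constant and $O(\kappa\log\kappa)$. The algorithm adapts the Hilbert-space lift of Nylöf et al. from variational inference to Langevin trajectories.

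## 1. Introduction

For $\kappa>1$, let $\mathcal V(d,\kappa)$ be the class of $1$-strongly convex functions $V:\mathbb R^d\to\mathbb R$ with $\kappa$-Lipschitz gradient, $V(0)=0$ and $\nabla V(0)=0$. The target distribution is $\pi\propto e^{-V}$.

A sampler of **depth** $k$ and **width** $W$ is a randomized algorithm that runs for $k$ rounds. In each round it chooses at most $W$ points and then receives $V$ and $\nabla V$ at those points. Computation between rounds is unrestricted. Its **error** is the supremum over $V\in\mathcal V(d,\kappa)$ of the total variation (TV) distance between $\pi$ and the law of its output.

Throughout, $\varepsilon\in(0,1)$ is the target error, $C$ denotes absolute constants, and

$$\theta=\kappa^{-1/2},\qquad \rho=1-\theta,\qquad \beta=\kappa-1,\qquad L=\log(3\kappa d/\varepsilon).$$

Thus $\rho^{2k}=e^{-k/c_\kappa}$ and $(\sqrt\kappa-1)/2\le c_\kappa\le\sqrt\kappa/2$.

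### 1.1 Previous results

**Upper bounds.** Shen and Lee [14] obtained depth $\widetilde O(\log^2 d)$ at fixed $\kappa$ and accuracy, in Wasserstein distance. Anari, Chewi and Vuong [1] did so in TV. The best previous bound is due to Zhou and Sugiyama [19], who obtained

$$\text{depth } O\big(\kappa(1+\log\kappa)\log(d\log(2\kappa)/\varepsilon^2)\big)\quad\text{at width } \widetilde O(\kappa^2d/\varepsilon^2).$$

**Lower bounds.** Dogariu [6] proved that, at fixed $\kappa$, depth $\lceil c\log d\rceil$ with $c<\zeta(\kappa)$ requires width $\exp(\Omega_\kappa(d^{1-c/\zeta(\kappa)}))$. His coefficient $\zeta(\kappa)$ stays bounded as $\kappa\to\infty$. He posed the following questions.

1. Where is the threshold in $c$ for polynomial width? Does it grow with $\kappa$, and at what rate?
2. Below the threshold, can a sampler attain stretched-exponential width with an exponent that decreases linearly in $c$? This was open even for $\kappa=2$.

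He also lists the optimal dependence of the depth on $\varepsilon$ as open.

**Sequential results** do not answer these questions. Accelerated samplers use $\widetilde O(\sqrt\kappa\,d^{1/4})$ queries from a warm start [18]. At $\kappa=2$, the total query complexity lies between $\exp(\Omega(\log^{1/3}d))$ [20] and $d^{o(1)}$ [13]. Gaussian lower bounds say nothing about depth at polynomial width, since one round of $d$ queries reveals a centered Gaussian target.

### 1.2 New results

**Theorem 1 (upper bound).** For every integer $k$ with $9\kappa\rho^{2k}\le1$, there is a sampler with error at most $\varepsilon$, depth $k+2$, and width at most

$$C\kappa^2d^2L^9\exp\big(C\kappa^3L^3\,d\rho^{2k}\big).$$

**Theorem 2 (lower bound).** If

$$\log(dW)\le10^{-5}\,\kappa^{-3/2}\,d\rho^{2k+4},$$

then every sampler of depth $k$ and width $W$ has error at least $1-4/d$.

Both bounds are governed by $d\rho^{2k}$. A simpler version of the algorithm has essentially the width of [19].

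**Proposition 3.** There is a sampler with error at most $\varepsilon$, depth $\lceil c_\kappa\log(64\kappa^3dL/\varepsilon^2)\rceil$, and width $O(\kappa^2dL/\varepsilon^2)$.

The following corollary answers both of Dogariu's questions above.

**Corollary 4 (depth–width tradeoff).** Fix $\kappa>1$, $\varepsilon\in(0,1)$ and $c>0$. Let $W^*$ be the least width that achieves error $\varepsilon$ at depth $\lceil c\log d\rceil$. As $d\to\infty$:

- if $c<c_\kappa$, then $\Omega(d^{1-c/c_\kappa})\le\log W^*\le O(d^{1-c/c_\kappa}\log^3d)$;
- if $c>c_\kappa$, then $W^*=O(d\log d)$.

**Corollary 5 (polynomial width).** Let $k^*$ be the least depth that achieves error $\varepsilon\le0.99$ at width $d^A$, for a constant $A$. Here $\kappa$ and $\varepsilon$ may depend on $d$, and $d\to\infty$.

- (a) If $A>2$, $1+\Omega(1)\le\kappa\le d^{o(1)}$ and $\log(1/\varepsilon)\le d^{o(1)}$, then $k^*=(1+o(1))\,c_\kappa\log d$.
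- (b) Fix $\gamma,B>0$ and let $A\ge4+9B$. If $2\le\kappa\le d^{2/3-\gamma}$ and $\log(1/\varepsilon)\le d^B$, then $k^*=\Theta(\sqrt\kappa\log d)$.
- (c) If $\kappa\ge d^{2/3}$, then $k^*=\Omega((d/\log d)^{1/3})$.

Zhou, Wang and Sugiyama [21] state an $\widetilde\Omega(d)$ round lower bound at error $e^{-\Theta(d)}$. Part (b) shows that no such bound holds in the present model, where the error concerns the unconditional output law, when $\kappa$ is bounded and any polynomial width is allowed. Hiding arguments, including ours, control the output only outside an exceptional event. They give no information about errors smaller than the probability of that event.

### 1.3 Ideas and their sources

Nylöf et al. [12] accelerate variational inference by lifting measures to a Hilbert space of maps from a reference measure. The lifted potential inherits the convexity and smoothness constants of $V$. The entropy is handled by an implicit step, so refining the discretization does not increase the number of gradient iterations.

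We apply this idea to maps from Gaussian noise to entire Langevin trajectories. The role of the entropy is played by the affine relation between a trajectory, its drift and its noise. The implicit step is then a linear recursion that needs no queries and acts separately on each noise sample. One gradient of the lifted potential is one parallel round.

This relation is not a subdifferential, so the FISTA iteration of [12] does not apply. Section 2 gives a splitting method that still converges at rate $\rho$. This is the rate of the triple momentum method [16], which was extended to composite minimization in [15]. Acceleration for a gradient plus a monotone operator also appears in [5]. Section 3 corrects the remaining error by rejection on path space, in the spirit of [2, 3].

The lower bound starts from a chain modeled on the exact worst-case functions of Drori and Taylor [7] and hides it by a random rotation, in the style of Nemirovski [10]. We make the chain robust without losing the rate $\rho$. We then modify the potential so that its mode is the origin while its typical samples still reveal the end of the chain.

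### 1.4 Standard facts used

**(F1)** [11, Theorem 2.1.5] If $f$ is convex with $\beta$-Lipschitz gradient, then
$$f(\bar y)\ge f(y)+\langle\nabla f(y),\bar y-y\rangle+\tfrac1{2\beta}\|\nabla f(\bar y)-\nabla f(y)\|^2 .$$

**(F2)** Let $X$ be $1$-strongly log-concave on $\mathbb R^p$ with mode $x_*$. Then $\mathbb E|X-x_*|^2\le p$. Every $K$-Lipschitz function $\phi$ satisfies $\Pr(\phi(X)>\mathbb E\phi(X)+t)\le e^{-t^2/(2K^2)}$.

**(F3)** The law $\mu_0=N(0,I/\kappa)$ satisfies $d\mu_0/d\pi\le\kappa^{d/2}$, because $|x|^2/2\le V(x)\le\kappa|x|^2/2$. Hence $\mathrm{KL}(\mu_0\|\pi)\le\frac d2\log\kappa$.

**(F4)** One step of the proximal sampler [8] from $X$ draws $Y\sim N(X,hI)$ and then draws a new point from $\pi^Y$, where
$$\pi^y(dx)\propto\exp\big(-V(x)-|x-y|^2/(2h)\big)\,dx .$$
After $N$ steps from $\mu_0$, the KL divergence to $\pi$ is at most $(1+h)^{-2N}\,\mathrm{KL}(\mu_0\|\pi)$ [4, Theorem 3].

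**(F5)** [17, Theorem 1] For $h\le1/(4\kappa^2)$, the Langevin chain $x_{n+1}=x_n-h\nabla V(x_n)+N(0,2hI)$ started from $\mu_0$ satisfies
$$\mathrm{KL}(\mathrm{Law}(x_n)\|\pi)\le e^{-nh}\,\mathrm{KL}(\mu_0\|\pi)+8hd\kappa^2 .$$

## 2. Computing a whole trajectory at the optimal rate

### 2.1 An accelerated splitting

Let $\mathcal H$ be a Euclidean space. Let $F:\mathcal H\to\mathbb R$ be $1$-strongly convex with $\kappa$-Lipschitz gradient and $\nabla F(0)=0$. Put $\sigma=1-\rho^2/2$. Let $\mathcal A\subset\mathcal H\times\mathcal H$ satisfy three conditions.

- **(A1)** For all $(z,b),(\bar z,\bar b)\in\mathcal A$, we have $\langle z-\bar z,b-\bar b\rangle\le\frac1{8\kappa}\|b-\bar b\|^2$.
- **(A2)** For every $q\in\mathcal H$ there is $(z,b)\in\mathcal A$ with $\sqrt\kappa\,z-\sigma b=q$.
- **(A3)** There is $x^*$ with $(x^*,\nabla F(x^*))\in\mathcal A$.

Start from $u^0=q^0=0$. For $j=0,1,\dots$, let $(z^j,b^j)$ be a pair given by (A2) for $q^j$, and set

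$$\begin{aligned}
p^j&=q^j+b^j-z^j, & y^j&=\rho^2u^j+\tfrac2\beta p^j, & g^j&=\nabla F(y^j)-y^j,\\
u^{j+1}&=y^j-g^j/\beta, & q^{j+1}&=p^j-g^j .
\end{aligned}\tag{1}$$

Computing $(z^k,b^k)$ takes $k$ evaluations of $\nabla F$.

**Lemma 6.** For all $k\ge0$,

$$\|z^k-x^*\|\le\tfrac32\sqrt\kappa\,\rho^k\|x^*\|,\qquad \|b^k-\nabla F(z^k)\|\le\tfrac92\kappa^{3/2}\rho^k\|x^*\| .$$

*Proof.* Let $f=F-\frac12\|\cdot\|^2$, which is convex with $\beta$-Lipschitz gradient. Since $\sqrt\kappa-1=\rho\sqrt\kappa$,

$$p^j=\rho\big(\sqrt\kappa\,z^j+\tfrac\rho2b^j\big).\tag{2}$$

Define

$$z^*=y^*=x^*,\quad b^*=\nabla F(x^*),\quad g^*=b^*-x^*,$$
$$q^*=\sqrt\kappa\,x^*-\sigma b^*,\quad p^*=q^*+g^*,\quad u^*=x^*-g^*/\beta .$$

These values form a fixed point of (1). The only equation that needs checking is the one for $y$, and by (2),

$$\rho^2u^*+\tfrac2\beta p^*=\frac{\rho^2\kappa+2\rho\sqrt\kappa}{\beta}\,x^*=x^* .$$

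Below, a tilde denotes the difference from the starred value.

*The implicit step contracts.* Dropping the index $j$, equation (2) gives

$$\|\tilde p\|^2-\rho^2\|\tilde q\|^2=\rho^2\big(\sigma+\tfrac\rho2\big)\Big[2\sqrt\kappa\,\langle\tilde z,\tilde b\rangle-\big(\sigma-\tfrac\rho2\big)\|\tilde b\|^2\Big]\le0.\tag{3}$$

The inequality holds because $\sigma-\rho/2=\theta(1+\rho/2)\ge\theta$, while $2\sqrt\kappa\langle\tilde z,\tilde b\rangle\le\frac\theta4\|\tilde b\|^2$ by (A1).

*The gradient step.* Define

$$D(y)=f(y)-f(x^*)-\langle g^*,y-x^*\rangle-\tfrac1{2\beta}\|\nabla f(y)-g^*\|^2,\qquad U(y)=y-\nabla f(y)/\beta .$$

Expanding the squares shows that (F1) is equivalent to

$$D(y)-D(\bar y)\le\langle\nabla f(y)-g^*,\,U(y)-U(\bar y)\rangle.\tag{4}$$

We have $D(x^*)=0$, and taking $y=x^*$ shows that $D\ge0$.

Put $y^{-1}=0$, so that $u^j=U(y^{j-1})$ for all $j\ge0$. Apply (4) at $y=y^j$ twice: with $\bar y=y^{j-1}$ and weight $\rho^2$, and with $\bar y=x^*$ and weight $1-\rho^2$. Adding the two gives

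$$\beta\big[D(y^j)-\rho^2D(y^{j-1})\big]\le\beta\langle\tilde g^j,\tilde u^{j+1}-\rho^2\tilde u^j\rangle=\langle\tilde g^j,2\tilde p^j-\tilde g^j\rangle=\|\tilde p^j\|^2-\|\tilde q^{j+1}\|^2 .$$

By (3), the energy $E_j=\beta D(y^{j-1})+\|\tilde q^j\|^2$ therefore satisfies $E_{j+1}\le\rho^2E_j$.

*Conclusion.* By (4),
$$D(0)\le\langle g^*,x^*-g^*/\beta\rangle\le\beta\|x^*\|^2/4.$$
Since $\langle x^*,b^*\rangle\ge0$ and $\|b^*\|\le\kappa\|x^*\|$, we also have $\|q^*\|^2\le2\kappa^2\|x^*\|^2$. Hence $E_0\le\frac94\kappa^2\|x^*\|^2$, and

$$\|\tilde q^k\|\le\tfrac32\kappa\rho^k\|x^*\| .$$

Finally, (A1) and $\sigma\ge1/2$ give

$$\|\tilde q\|^2\ge\kappa\|\tilde z\|^2+\sigma(\sigma-\theta/4)\|\tilde b\|^2\ge\kappa\|\tilde z\|^2+\tfrac18\|\tilde b\|^2 .$$

This proves the first bound. The second follows from

$$\|b-\nabla F(z)\|\le\|\tilde b\|+\kappa\|\tilde z\|\le\sqrt{8+\kappa}\,\|\tilde q\|\le3\sqrt\kappa\,\|\tilde q\|.\qquad\blacksquare$$

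### 2.2 The lift

Fix $0<h\le1/(4\kappa)$ and integers $N,k$. Take

$$\mathcal H=(\mathbb R^d)^N,\qquad \|z\|^2=\sum_{n=0}^{N-1}|z_n|^2,\qquad F(z)=\sum_{n=0}^{N-1}V(z_n).$$

Then $F$ has the same convexity and smoothness constants as $V$, for all $N$ and $h$. One evaluation of $\nabla F$ is one round of width $N$.

An **input** is a tuple $(s,\eta_0,\dots,\eta_{N-2})\in(\mathbb R^d)^N$. For a given input, let $\mathcal A$ be the set of pairs $(z,b)$ with

$$z_0=s,\qquad z_{n+1}=z_n-hb_n+\eta_n\quad(0\le n\le N-2).\tag{5}$$

We check the three conditions.

For (A1), let $(\Delta z,\Delta b)$ be the difference of two pairs in $\mathcal A$. Telescoping gives
$$0\le|\Delta z_{N-1}-h\Delta b_{N-1}|^2=-2h\langle\Delta z,\Delta b\rangle+h^2\|\Delta b\|^2 .$$
This implies (A1), since $h/2\le1/(8\kappa)$.

For (A2), run (5) forward with $b_n=(\sqrt\kappa\,z_n-q_n)/\sigma$. This is a linear recursion and uses no queries.

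For (A3), run (5) with $b_n=\nabla V(z_n)$. We call the result $x^*$ the **exact trajectory**.

**Lemma 7.** Let $(z,b)=(z^k,b^k)$ be the result of $k$ rounds of (1), and let $r_n=b_n-\nabla V(z_n)$.

- (a) The vectors $z_n,b_n$ depend only on $(s,\eta_0,\dots,\eta_{n-1})$. The map from the input to $z$ is a bijection, and $b_n$ is a continuous function of $z_0,\dots,z_n$.
- (b) $\|r\|\le\frac92\kappa^{3/2}\rho^k\|x^*\|$.
- (c) If $9\kappa\rho^{2k}\le1$, then $\|r\|\le9\kappa^{3/2}\rho^k\|z\|$.

*Proof.* The operations in (1) act coordinatewise, and the recursion for (A2) runs forward in $n$. By induction, coordinate $n$ of every iterate is a continuous function of $(s,\eta_0,\dots,\eta_{n-1})$. Given any $z$, the equations $s=z_0$ and $\eta_n=z_{n+1}-z_n+hb_n$ recursively determine the unique input that produces it. This proves (a).

Part (b) is Lemma 6. Under the hypothesis of (c), Lemma 6 also gives $\|z-x^*\|\le\|x^*\|/2$, so $\|x^*\|\le2\|z\|$. ∎

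Part (c) is a deterministic inequality that holds for every path $z$. We may therefore use it under any law on paths.

We also need a bound on the Langevin chain. Suppose $x_0\sim N(0,\alpha I)$ with $\alpha\le2$, and $x_{n+1}=x_n-h\nabla V(x_n)+N(0,2hI)$. Then

$$\mathbb E|x_n|^2\le2d,\qquad \Pr\big(|x_n|>\sqrt{2d}+2\sqrt t\big)\le e^{-t}.\tag{6}$$

Indeed, $x\mapsto x-h\nabla V(x)$ fixes $0$ and is $(1-h)$-Lipschitz, and $2(1-h)^2+2h\le2$. By induction, $\mathbb E|x_n|^2\le2d$, and $x_n$ is a $\sqrt2$-Lipschitz function of the underlying standard Gaussians. Now apply (F2).

### 2.3 Proof of Proposition 3

Take $h=\varepsilon^2/(32\kappa^2d)$ and $N=1+\lceil2L/h\rceil$, so that $Nh\le3L$. Draw $s\sim\mu_0$ and $\eta_n\sim N(0,2hI)$ independently. Run $k$ rounds of (1) and output $z_{N-1}$.

By (F3) and (F5), $\mathrm{KL}(\mathrm{Law}(x^*_{N-1})\|\pi)\le\varepsilon^2/2$. By Lemma 7(a), the conditional law of $z_{n+1}$ given $z_0,\dots,z_n$ is $N(z_n-hb_n,2hI)$. The chain rule for KL, Lemma 7(b) and (6) give

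$$\mathrm{KL}(\mathrm{Law}(z)\,\|\,\mathrm{Law}(x^*))\le\tfrac h4\,\mathbb E\|r\|^2\le31\,\kappa^3\rho^{2k}dL .$$

For the stated $k$, this is at most $\varepsilon^2/2$. Pinsker's inequality and the triangle inequality for TV finish the proof. ∎

## 3. Proof of Theorem 1

We use the approximate trajectory as a rejection-sampling proposal for a trajectory of the proximal sampler. For a large absolute constant $C_0\ge200$, set

$$\lambda=\lceil C_0L\rceil,\quad h=\frac1{\kappa^2d^2\lambda^6},\quad N=\lceil\lambda/h\rceil,\quad R=4\sqrt{d\lambda},\quad \tau=8\kappa hd\lambda .$$

Then $Nh\le2\lambda$, $N\le2\kappa^2d^2\lambda^7$, $\tau\le1/e$ and $N\tau^2\le128/\lambda^3$.

### 3.1 A computable weight for one step

Let $\gamma^y=N(y-h\nabla V(y),hI)$, and let

$$B_y(x)=V(x)-V(y)-\langle\nabla V(y),x-y\rangle\in\big[0,\tfrac\kappa2|x-y|^2\big].$$

Completing the square shows that $\pi^y\propto e^{-B_y}\gamma^y$. Put

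$$e_y=\exp(-\min\{B_y,\tau\}),\qquad Z_y=\int e_y\,d\gamma^y\in[e^{-\tau},1].$$

We estimate $1/Z_y$ by a geometric series, a standard device (see [9]). Let $\zeta=(\zeta_1,\dots,\zeta_\lambda)$ be independent standard Gaussian vectors. Set $\Pi_0=1$ and

$$\Pi_j=\prod_{i=1}^j\Big(1-e_y\big(y-h\nabla V(y)+\sqrt h\,\zeta_i\big)\Big),\qquad \omega(y,x,\zeta)=e_y(x)\sum_{j=0}^{\lambda-1}\Pi_j+\Pi_\lambda .$$

**Lemma 8.** We have $e^{-\tau}\le\omega\le e^\tau$. The measure $\hat\pi^y(dx)=\mathbb E_\zeta[\omega(y,x,\zeta)]\,\gamma^y(dx)$ is a probability measure. If $|y|\le R$, then $\mathrm{TV}(\hat\pi^y,\pi^y)\le2e^{-\lambda}$.

*Proof.* The range of $\omega$ follows from $e^{-\tau}\le e_y\le1$ and $0\le\Pi_j\le(1-e^{-\tau})^j$. Since $\mathbb E\,\Pi_j=(1-Z_y)^j$, we have

$$\hat\pi^y=(1-t)\bar\pi^y+t\gamma^y,\qquad\text{where }\bar\pi^y=e_y\gamma^y/Z_y\text{ and }t=(1-Z_y)^\lambda\le\tau^\lambda\le e^{-\lambda}.$$

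The unnormalized density $e^{-B_y}$ is at most $e_y$, with equality on $\{B_y\le\tau\}$. Hence $\pi^y\ge\bar\pi^y$ on that set, and

$$\mathrm{TV}(\pi^y,\bar\pi^y)\le\bar\pi^y(B_y>\tau)\le\gamma^y(B_y>\tau).$$

Let $|y|\le R$ and $x\sim\gamma^y$. By (F2), with probability at least $1-e^{-\lambda}$,

$$|x-y|\le h\kappa R+\sqrt h\,(\sqrt d+\sqrt{2\lambda})\le4\sqrt{hd\lambda}.$$

In that case $B_y(x)\le\tau$. ∎

### 3.2 Three laws on paths

We define three laws for the sequence $(Y_n,X_n,\zeta^{(n)})_{0\le n<N}$.

**The proposal $\mathsf Q$.** Independently draw $s\sim N(0,(\kappa^{-1}+h)I)$, standard Gaussian vectors $\xi_n,\xi_n'$, and copies $\zeta^{(n)}$ of $\zeta$. Run $k$ rounds of (1) on the input given by $s$ and $\eta_n=\sqrt h(\xi_n+\xi_n')$. Set

$$Y_n=z_n,\qquad X_n=Y_n-hb_n+\sqrt h\,\xi_n .$$

By Lemma 7(a), $b_n$ is a function of $Y_0,\dots,Y_n$. The successive conditional laws are

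$$X_n\sim N(Y_n-hb_n,hI),\qquad Y_{n+1}\sim N(X_n,hI).$$

From now on, $b_n$ and $r_n=b_n-\nabla V(Y_n)$ denote these fixed functions of the path, under every law.

**The Langevin law $\mathsf U$.** This law has the same initial distribution and transitions as $\mathsf Q$, except that $X_n\sim\gamma^{Y_n}$. Under $\mathsf U$, the sequence $(Y_n)$ is the Langevin chain of (6), and

$$G_n=\frac{X_n-Y_n+h\nabla V(Y_n)}{\sqrt h}$$

is standard Gaussian given the past up to $Y_n$. Dividing the Gaussian densities gives

$$\frac{d\mathsf U}{d\mathsf Q}=e^{M+S/2},\qquad M=\sqrt h\sum_n\langle r_n,G_n\rangle,\qquad S=h\|r\|^2 .$$

**The corrected law $\mathsf P$.** Let $\Omega=\prod_n\omega(Y_n,X_n,\zeta^{(n)})$ and $d\mathsf P=\Omega\,d\mathsf U$. Under $\mathsf U$, each factor of $\Omega$ has conditional mean one given the past up to $Y_n$. So $\mathsf P$ is a probability law. Under it, $(Y_n,X_n)$ is the Markov chain with $X_n\sim\hat\pi^{Y_n}$ and $Y_{n+1}\sim N(X_n,hI)$.

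The likelihood ratio

$$\Xi=\frac{d\mathsf P}{d\mathsf Q}=\Omega\,e^{M+S/2}$$

can be computed in two further rounds. The first queries all $Y_n$ and $X_n$. The second queries the $N\lambda$ auxiliary points in the definition of $\omega$.

### 3.3 The likelihood ratio is rarely large

For $t>0$ we have $\omega^t\le e^{t(\omega-1)}$. By Hoeffding's lemma, the conditional mean of $\omega^t$ under $\mathsf U$ is at most
$$\exp\big(t^2(e^\tau-e^{-\tau})^2/8\big)\le e^{t^2\tau^2}.$$
Therefore

$$\mathbb E_{\mathsf U}\,\Omega^t\le e^{Nt^2\tau^2}\le2\qquad(0<t\le\lambda).\tag{7}$$

Define the bad event

$$\mathcal B=\{\max_n|Y_n|>R\}\cup\{\Omega>e\}\cup\{M>1+\lambda S/2\}.$$

Under $\mathsf U$, the first event has probability at most $Ne^{-\lambda}$, by (6). The second has probability at most $2e^{-\lambda}$, by (7). The third has probability at most $e^{-\lambda}$, because $\mathbb E_{\mathsf U}\exp(\lambda M-\lambda^2S/2)=1$.

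Cauchy–Schwarz and (7) with $t=2$ give

$$\mathsf P(\mathcal B)\le\delta:=\sqrt{2(N+3)e^{-\lambda}} .$$

For $C_0$ large enough, $\delta\le\varepsilon/8$.

Outside $\mathcal B$, Lemma 7(c) gives

$$S\le81\kappa^3\rho^{2k}\,hNR^2\le2592\,\kappa^3\lambda^2d\rho^{2k}.$$

Hence, outside $\mathcal B$,

$$\Xi\le e^{2+\lambda S}\le K:=\exp\big(2+2592\,\kappa^3\lambda^3d\rho^{2k}\big).$$

### 3.4 The sampler

In parallel, generate $\lceil\lambda K\rceil$ independent paths from $\mathsf Q$ and compute their ratios $\Xi$. Accept each path with probability $\Xi\,\mathbf 1_{\{\Xi\le K\}}/K$. Output $X_{N-1}$ from the first accepted path, or output $0$ if none is accepted.

The depth is $k+2$. The width is at most $\lceil\lambda K\rceil N\lambda$, which is within the claimed bound. There are four sources of error.

1. Each path is accepted with probability $\mathsf P(\Xi\le K)/K\ge1/(2K)$. So no path is accepted with probability at most $e^{-\lambda/2}$.
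2. An accepted path has law $\mathsf P(\,\cdot\mid\Xi\le K)$, which is within $\delta$ of $\mathsf P$ in TV.
3. Couple $\mathsf P$ step by step with the proximal sampler started from $\mu_0$. Both have the same law for $Y_0$. By Lemma 8, they disagree with probability at most $\mathsf P(\max_n|Y_n|>R)+2Ne^{-\lambda}\le2\delta$.
4. By (F3), (F4) and Pinsker's inequality, the $N$-th iterate of the proximal sampler is within $\frac12\sqrt{e^{-\lambda}d\log\kappa}$ of $\pi$ in TV.

For $C_0$ large enough, these errors sum to at most $\varepsilon$. ∎

## 4. Proof of Theorem 2

The claim is empty for $d\le4$, so assume $d\ge5$. Put

$$m=k+1,\qquad \Lambda=\log(dW)\ge1,\qquad w=15\sqrt\Lambda .$$

The hypothesis reads $\Lambda\le10^{-5}\theta^3\rho^{2m+2}d$. It implies $d\ge10^5$ and $e^{-2m\theta}\ge\rho^{2m}\ge1/d$. Hence

$$m\le\Lambda/\theta\le10^{-5}d.\tag{8}$$

For a proper closed convex function $\Phi$, write

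$$\operatorname{env}\Phi(x)=\min_u\Big\{\Phi(u)+\tfrac\beta2|x-u|^2\Big\},$$

and let $\operatorname{prox}_\Phi(x)$ be the minimizer. We use the standard properties of this Moreau envelope. It is convex, its gradient $\beta(x-\operatorname{prox}_\Phi(x))$ is $\beta$-Lipschitz, and $\operatorname{prox}_\Phi$ is $1$-Lipschitz.

### 4.1 The hard potentials

Write $x=(x',x'')\in\mathbb R^n\times\mathbb R^{d-n}$ with $n=\lfloor d/2\rfloor$. Let $v_1,\dots,v_m$ be orthonormal vectors in $\mathbb R^n$. Set $v_{m+1}=0$, $a_{m+1}=0$, and

$$a_j=\frac w\theta\big(2\rho^{\,j-m-1}-1\big)\qquad(1\le j\le m).$$

These numbers are positive and satisfy

$$\rho a_j-a_{j+1}\ge w\quad(1\le j\le m),\qquad a_m\ge w/\theta.\tag{9}$$

For $1\le j\le m+1$, define

$$g_j=\sum_{i<j}a_iv_i+\frac{a_j}\theta v_j .$$

Let $g_*=g_{m+1}=\sum_{i\le m}a_iv_i$ and $u_*=-\frac\kappa\beta g_*$. Define the affine functions

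$$\ell_j(u')=\langle g_j,u'-u_*\rangle=\langle g_j,u'\rangle+\frac\kappa\beta\Big(\sum_{i<j}a_i^2+\frac{a_j^2}\theta\Big).$$

The second expression shows that $\ell_j$ depends only on $v_1,\dots,v_j$.

We record some size bounds. Let $\Gamma^2=4w^2\theta^{-3}\rho^{-2m}$. The hypothesis gives $\Gamma\le\rho\sqrt d/10$. From the definition of $a_j$, we have $\sum_ja_j^2\le\Gamma^2$ and $a_j^2\le\theta\Gamma^2$. Since $\beta\ge\kappa\rho$, it follows that

$$|g_*|\le\Gamma,\qquad \frac{|g_j|}\beta\le\frac{2\Gamma}\rho\le\frac{\sqrt d}5,\qquad \ell_j(0)\le\frac{2\Gamma^2}\rho\le\frac{\rho d}{50}.\tag{10}$$

Let $\psi(u'')=\frac\beta2|u''|^2-\frac{\rho d}{32}$. For $1\le j\le m+1$, define

$$\Phi_j(u)=\begin{cases}\max\big\{0,\ \max_{i\le j}\ell_i(u')+\psi(u'')\big\}&\text{if }|u'|\le2\sqrt d,\\+\infty&\text{otherwise,}\end{cases}$$

and put $V_j=\frac12|\cdot|^2+\operatorname{env}\Phi_j$. The hard potential is $V=V_{m+1}$.

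Each $\Phi_j$ is convex and nonnegative, and $\Phi_j(0)=0$ by (10). Hence every $V_j$ belongs to $\mathcal V(d,\kappa)$.

The three modifications of the chain $\max_i\ell_i$ have separate purposes. The maximum with $0$ places the mode at the origin. The term $\psi$ makes that maximum inactive at typical samples. The ball constraint prevents queries of very large norm from revealing more of the chain.

### 4.2 A round reveals at most one direction

For $1\le j\le m$, define the open set

$$O_j=\Big\{y:\ |\langle y',v_i\rangle|<5\sqrt{\Lambda/d}\,\max\{|y'|,\sqrt d\}\ \text{ for all }j\le i\le m\Big\}.$$

**Lemma 9.** $V=V_j$ on $O_j$. Consequently, $\nabla V=\nabla V_j$ on $O_j$.

*Proof.* Let $y\in O_j$ and $u=\operatorname{prox}_{\Phi_j}(y)$. The optimality condition in $u'$ gives

$$u'=\frac{\beta y'-g}{\beta+\nu}\qquad\text{for some }g\in\operatorname{conv}\{0,g_1,\dots,g_j\}\text{ and }\nu\ge0 .$$

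By (10),
$$\frac\beta{\beta+\nu}|y'|\le|u'|+\frac{|g|}\beta\le3\sqrt d.$$
Since $y\in O_j$, this implies $\frac\beta{\beta+\nu}|\langle y',v_i\rangle|\le w$ for all $i\ge j$.

Moreover, $0\le\langle g,v_j\rangle\le a_j/\theta$, and $\langle g,v_i\rangle=0$ for $i>j$. So the numbers $t_i=\langle u',v_i\rangle$ satisfy

$$-w-\frac{a_i}{\theta\beta}\le t_i\le w\qquad(j\le i\le m+1).$$

We have $\theta(g_{i+1}-g_i)=a_{i+1}v_{i+1}-\rho a_iv_i$. Using $1/\theta=\kappa\theta$, we obtain for $j\le i\le m$

$$\begin{aligned}
\theta\big(\ell_{i+1}(u')-\ell_i(u')\big)&=a_{i+1}t_{i+1}-\rho a_it_i+\frac\kappa\beta\big(a_{i+1}^2-\rho a_i^2\big)\\
&\le w(a_{i+1}+\rho a_i)+\frac\kappa\beta\big(a_{i+1}^2-\rho^2a_i^2\big)\\
&=(a_{i+1}+\rho a_i)\Big(w-\frac\kappa\beta(\rho a_i-a_{i+1})\Big)\le0 .
\end{aligned}$$

The last inequality uses (9) and $\kappa>\beta$.

Thus no later affine function exceeds $\ell_j$ at $u'$, and $\Phi_{m+1}(u)=\Phi_j(u)$. Since $\Phi_{m+1}\ge\Phi_j$ everywhere, the two envelopes agree at $y$. ∎

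**Lemma 10.** For every sampler of depth $k$ and width $W$, there is a choice of $v_1,\dots,v_m$ for which the output lies in $O_m$ with probability at least $1-1/d$.

*Proof.* Choose the orthonormal frame uniformly at random. Consider a modified run in which round $j$ is answered using $V_j$. Regard the output as the single query of round $m$. In this run, the queries of round $j$ depend only on the sampler's randomness and on $v_1,\dots,v_{j-1}$.

Condition on these variables. By (8), each $v_i$ with $j\le i\le m$ is uniform on the unit sphere of a subspace of dimension $p\ge d/4$. For a fixed unit vector $e$, the spherical cap bound gives $\Pr(|\langle e,v_i\rangle|\ge t)\le2e^{-pt^2/2}$.

There are at most $mW$ queries, each subject to at most $m$ constraints. So every query of round $j$ lies in $O_j$, for all $j\le m$, except with probability at most

$$2m^2We^{-25\Lambda/8}\le1/d .$$

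On this event, Lemma 9 and induction on the round show that the modified run coincides with the true run. Averaging over the frame gives the claim. ∎

### 4.3 A true sample reveals the last direction

**Lemma 11.** For every frame, $\pi(O_m)\le3/d$.

*Proof.* Define

$$H=\max_{j\le m+1}\ell_j,\qquad \Phi^\circ(u)=H(u')+\psi(u''),\qquad V^\circ=\tfrac12|\cdot|^2+\operatorname{env}\Phi^\circ .$$

Then $V\ge V^\circ$, and

$$V^\circ(x)=\tfrac12|x'|^2+\operatorname{env}H(x')+\tfrac{\kappa+1}4|x''|^2-\tfrac{\rho d}{32}.$$

Let $\pi^\circ\propto e^{-V^\circ}$. Let $P$ be the orthogonal projection onto $\operatorname{span}(v_1,\dots,v_m)$, and let $x_*=-g_*$.

All the $\ell_j$ vanish at $u_*$, so $\beta(x_*-u_*)=g_*\in\partial H(u_*)$. Hence $\operatorname{prox}_H(x_*)=u_*$ and $\nabla\operatorname{env}H(x_*)=-x_*$. Under $\pi^\circ$, the block $x'$ is therefore $1$-strongly log-concave with mode $x_*$. Since $\operatorname{env}H(x')$ depends only on $Px'$, the same holds for $Px'$ in dimension $m$. Also, $x''\sim N(0,\frac2{\kappa+1}I)$.

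Let $\mathcal G$ be the set of points $x$ satisfying

$$|Px'-x_*|\le3\sqrt\Lambda/\theta,\qquad |x'|\le\sqrt d,\qquad \tfrac\beta8|x''|^2\ge\tfrac{\rho d}{16}.$$

Each condition fails with $\pi^\circ$-probability at most $1/d$:

- By (8), $\sqrt m+\sqrt{2\Lambda}\le3\sqrt\Lambda/\theta$. So by (F2), the first fails with probability at most $e^{-\Lambda}$.
- We have $\Gamma+\sqrt n+\sqrt d/6\le\sqrt d$. So by (F2), the second fails with probability at most $e^{-d/72}$.
- We have $\frac{\kappa-1}{\kappa+1}\ge\rho$. So the third fails with probability at most $\Pr(\chi^2_{d-n}<d/4)\le e^{-d/32}$.

Next we show that $V=V^\circ$ on $\mathcal G$. Let $x\in\mathcal G$ and

$$u=\operatorname{prox}_{\Phi^\circ}(x)=\big(\operatorname{prox}_H(x'),\,x''/2\big).$$

By (10), $|u'|\le|x'|+\max_j|g_j|/\beta\le2\sqrt d$. Since $Pu'=\operatorname{prox}_H(Px')$, we also have

$$|Pu'-u_*|\le|Px'-x_*|\le a_m\le\Gamma .$$

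Therefore

$$\Phi^\circ(u)\ge\langle g_*,Pu'-u_*\rangle+\tfrac\beta8|x''|^2-\tfrac{\rho d}{32}\ge-\Gamma^2+\tfrac{\rho d}{32}\ge0 .$$

Thus $\Phi_{m+1}(u)=\Phi^\circ(u)$, which gives $V(x)=V^\circ(x)$.

Since $V\ge V^\circ$ everywhere, with equality on $\mathcal G$, we conclude that

$$\pi(\mathcal G)\ge\pi^\circ(\mathcal G)\ge1-3/d .$$

On $\mathcal G$ we have $|x'|\le\sqrt d$ and, by (9),

$$|\langle x',v_m\rangle|\ge a_m-3\sqrt\Lambda/\theta\ge12\sqrt\Lambda .$$

So $\mathcal G$ is disjoint from $O_m$. ∎

By Lemmas 10 and 11, the set $O_m$ witnesses a TV distance of at least $1-4/d$. This proves Theorem 2. ∎

Because $O_j$ is open, the same proof applies to any oracle whose answer depends only on $V$ in arbitrarily small neighborhoods of the query.

## 5. Proofs of the corollaries

**Corollary 4.** For fixed $\kappa$ and $k=c\log d+O(1)$, we have $d\rho^{2k}=\Theta(d^{1-c/c_\kappa})$. If $c<c_\kappa$, this quantity dominates $\log d$, and Theorems 1 and 2 give the two bounds. If $c>c_\kappa$, apply Proposition 3, whose depth is $c_\kappa\log d+O(\log\log d)$. ∎

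**Corollary 5.** For large $d$, Theorem 2 gives

$$k^*\ge c_\kappa\log\frac{d}{10^5\,\kappa^{3/2}(A+1)\log d}-2 .$$

Theorem 1 with $k=\lceil c_\kappa\log(9\kappa^3L^3d)\rceil$ gives

$$k^*\le c_\kappa\log(9\kappa^3L^3d)+3\qquad\text{whenever }d^A\ge C\kappa^2d^2L^9 .$$

Parts (a) and (b) follow.

For (c), note that $\mathcal V(d,\kappa)$ grows with $\kappa$. Apply the lower bound with the smaller condition number $\kappa_0$ defined by $\kappa_0^{3/2}=d/(10^6(A+1)\log d)$. It gives $k^*\ge c_{\kappa_0}\log10-2$, which is $\Omega((d/\log d)^{1/3})$. ∎

## 6. What remains open

Our upper and lower bounds on the depth match in order only for $\kappa\le d^{2/3-\gamma}$. We also do not resolve the further question in [6] of whether width $d^{o(1)}$ suffices at logarithmic depth.

## References

1. N. Anari, S. Chewi, T.-D. Vuong. Fast parallel sampling under isoperimetry. COLT, 2024.
2. A. Beskos, G. O. Roberts. Exact simulation of diffusions. *Ann. Appl. Probab.*, 2005.
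3. F. Chen, S. Chewi, A. Rakhlin, M. S. Zhang. Exact simulation of diffusions and improved algorithms for log-concave sampling. arXiv:2608.05022.
4. Y. Chen, S. Chewi, A. Salim, A. Wibisono. Improved analysis for a proximal algorithm for sampling. COLT, 2022.
5. Y. Chen, G. Lan, Y. Ouyang. Accelerated schemes for a class of variational inequalities. *Math. Program.*, 2017.
6. E. Dogariu. Sharp lower bounds for parallel log-concave sampling. arXiv:2611.15849.
7. Y. Drori, A. Taylor. On the oracle complexity of smooth strongly convex minimization. *J. Complexity*, 2022.
8. Y. T. Lee, R. Shen, K. Tian. Structured logconcave sampling with a restricted Gaussian oracle. COLT, 2021.
9. A.-M. Lyne, M. Girolami, Y. Atchadé, H. Strathmann, D. Simpson. On Russian roulette estimates for Bayesian inference with doubly-intractable likelihoods. *Statist. Sci.*, 2015.
10. A. Nemirovski. On parallel complexity of nonsmooth convex optimization. *J. Complexity*, 1994.
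11. Y. Nesterov. *Lectures on Convex Optimization*. Springer, 2018.
12. J. Nylöf, S. Nietert, J. Pallage, G. Ferrari-Trecate, D. Kuhn, J. Lygeros. An accelerated proximal gradient method for Wasserstein space. arXiv:2611.08468.
13. OpenAI. Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, September 2026.
14. R. Shen, Y. T. Lee. The randomized midpoint method for log-concave sampling. NeurIPS, 2019.
15. M. Upadhyaya, D. Berg Thomsen, A. Dieuleveut, A. B. Taylor. An optimal first-order method for smooth and strongly convex composite optimization and its stationary limit. arXiv:2605.22929.
16. B. Van Scoy, R. A. Freeman, K. M. Lynch. The fastest known globally convergent first-order method for minimizing strongly convex functions. *IEEE Control Syst. Lett.*, 2018.
17. S. Vempala, A. Wibisono. Rapid convergence of the unadjusted Langevin algorithm: isoperimetry suffices. NeurIPS, 2019.
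18. B. Yuan, W. Guo, Y. Chen. Reflected proximal dynamics for accelerated high-accuracy log-concave sampling and beyond. arXiv:2610.16248.
19. H. Zhou, M. Sugiyama. Parallel simulation for log-concave sampling and score-based diffusion models. ICML, 2025. arXiv:2412.07435.
20. H. Zhou, T. Suzuki. Towards the query complexity of sampling under strong log-concavity and log-Sobolev inequalities. arXiv:2611.05813.
21. H. Zhou, B. Wang, M. Sugiyama. The adaptive complexity of parallelized log-concave sampling. ICLR, 2025.
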